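# Polydisks in the four-ball: folding is optimal up to ratio three, and bounds within one for every ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let β(a) be the infimum of the capacities of four-balls into which the polydisk P(a,1) embeds symplectically. Christianson and Nelson proved that β(a) = 2 + a/2 for 2 ≤ a ≤ 2.548…. We prove this for 2 ≤ a ≤ 3 and show that it fails for every a > 4. For every a ≥ 2 we determine β(a) up to an additive error less than 1. In particular, no four-dimensional polydisk fully fills a ball.

## 1. Introduction

Write
$$P(a,1)=\{\pi|z_1|^2\le a,\ \pi|z_2|^2\le 1\},\qquad B(c)=\{\pi|z_1|^2+\pi|z_2|^2\le c\}.$$
For $a\ge1$, let $\beta(a)$ be the infimum of those $c$ for which $P(a,1)$ embeds symplectically into $B(c)$. Let $\mathbb{CP}^2(c)$ be the projective plane whose lines have area $c$. The complement of a line in it is $\operatorname{int}B(c)$.

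### Previous results

Volume gives $\beta(a)\ge\sqrt{2a}$. Hind and Lisi [HL] proved that $\beta(2)=3$. Hutchings [Hu, Theorems 1.3 and 1.4] proved that $\beta(a)=1+a$ on $[1,2]$ and $\beta(a)=2+a/2$ on $[2,12/5]$. He also proved the lower bounds $(10+a)/4$ on $[2,4]$ and $(13+a)/5$ on $[9/2,7]$.

Christianson and Nelson [CN] extended the equality $\beta(a)=2+a/2$ to
$$2\le a\le \frac{\sqrt7-1}{\sqrt7-2}=2.548\ldots,$$
and showed that Hutchings' criterion, applied to minimal generators, goes no further. The criterion has since been generalized [Co, MST], but to my knowledge this has remained the largest known range.

For upper bounds, Schlenk's folding and multiple folding [Sch, Proposition 4.3.9] give
$$\beta(a)\le k+2+\frac{a-2}{2k}\qquad\text{for } 2(k^2-k+1)<a\le 2(k^2+k+1).\tag{1}$$
For $k=1$ this is the bound $2+a/2$ on $(2,6]$.

### New results

**Theorem A.** *Let $a\ge2$. If $\operatorname{int}P(a,1)$ embeds symplectically into $\mathbb{CP}^2(c)$, in particular if $P(a,1)$ embeds into $B(c)$, then*
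$$c\ \ge\ \min_{d\in\{2,4,5,6,\dots\}}\left(\frac{d+1}{2}+\frac{a+1}{d}\right).$$

**Theorem B.** *Let $d\ge1$ be an integer and let $c>d$. Then $P(a,1)$ embeds symplectically into $B(c)$ whenever*
$$c\ >\ \frac{d+3}{2}+\frac{a-1}{d}.$$

**Corollary.**

1. *$\beta(a)=2+a/2$ for $2\le a\le3$.*
2. *$\beta(a)\le (a+8)/3<2+a/2$ for every $a>4$.*
3. *For every $a\ge2$,*
$$\sqrt{2a+2}+\tfrac12\ \le\ \beta(a)\ \le\ \sqrt{2a-\tfrac74}+\tfrac32 .$$

*In particular, $\beta(a)>\sqrt{2a}$ for all $a\ge 1$.*

*Proof.* In Theorem A the term with $d=2$ is $2+a/2$. The term with index $d$ exceeds it by $(d-2)(d-a-1)/(2d)$, which is nonnegative for $d\ge4$ and $a\le3$. Together with Theorem B for $d=2$, this proves the first statement. The second is Theorem B for $d=3$.

The lower bound in the third statement follows from Theorem A and the AM–GM inequality. For the upper bound, apply Theorem B on the interval $\binom d2+1\le a\le\binom{d+1}2+1$. The bound it gives is affine in $a$ and takes the values $d+1$ and $d+2$ at the endpoints. The concave function $\sqrt{2a-7/4}+3/2$ has the same endpoint values.

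The last assertion follows, using $\beta(a)=1+a$ on $[1,2]$. ∎

Theorem A improves the lower bounds listed above for every $a>2.548\ldots$. Theorem B improves (1) for every $a>4$: take $d=3$ if $k=1$, and $d=2k$ if $k\ge2$. The exact value of $\beta(a)$ for $a>3$ is not determined here. In particular, it remains open whether folding is optimal on $(3,4]$.

### Method

We identify the open polydisk with $\mathbb C^2$ and use almost complex structures that are standard on larger and larger subsets of it. Closed holomorphic curves then converge to zero sets of polynomials $f(z,w)$, whose bidegrees are bounded by area. When little area is left over, the condition that $f$ be independent of $w$ is both open and closed. We carry this condition along a connected family of curves until it contradicts the area bound. Degree three needs a separate argument, which uses a pencil of rational sextics.

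The area bound is the analogue of Hutchings' action inequality [Hu], although we do not use embedded contact homology. Specializing point constraints onto a line is a classical device; see [CH]. Theorem B uses Lalonde–McDuff inflation [LM] along a nodal rational curve, in the spirit of the ellipsoid embeddings of Opshtein [Op] and McDuff–Siegel [MSi].

## 2. Families of holomorphic curves

All almost complex structures are tame. A *$J$-cycle* is a finite sum of closed irreducible $J$-holomorphic curves with positive integer coefficients. Cycles are topologized as currents. We use Gromov compactness, positivity of intersections and the adjunction formula freely; see [Gr, MS].

Put $k_d=d(d+3)/2$. We use two standard existence results.

* For generic $J$, the number of embedded degree $d$ curves in $\mathbb{CP}^2$ through $k_d$ generic points is odd [Gr, M2]. For every $J$, two distinct points lie on a unique $J$-line.
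* Suppose that a class in a closed symplectic four-manifold is represented by an embedded symplectic sphere of square zero. Then, for every $J$, each point lies on a connected $J$-cycle in that class [M1, MS].

**Lemma 1.** *Fix $J$ on $\mathbb{CP}^2$ and a continuous path $\mathbf q:[0,1]\to(\mathbb{CP}^2)^{k_D}$. There is a compact connected set of pairs $(t,Z)$, projecting onto $[0,1]$, in which each $Z$ is a $J$-cycle of degree $D$ through all points of $\mathbf q(t)$.*

*Proof.* Approximate the data by a generic smooth path of almost complex structures and points. A simple curve of degree $e$ and genus $g$ has index $2(3e-1+g)\le 2k_e$, with equality only if it is embedded. If a degree $D$ cycle is reducible or nonreduced, the degrees $e_i$ of its distinct components satisfy $\sum k_{e_i}<k_D$.

Hence only connected embedded curves satisfy the constraints along the generic path. The solutions form a compact one-manifold with an odd number of boundary points over each endpoint, so some arc joins the two ends. By Gromov compactness, these arcs have a Hausdorff limit as the perturbation tends to zero. This limit is the required set. ∎

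Suppose that $J$ is integrable near finitely many points, and let $Y$ be the complex blow-up at these points. Its almost complex structure is tamed by a small symplectic blow-up form. Cycles in the class $dL-\sum m_jE_j$ correspond to degree $d$ cycles in $\mathbb{CP}^2$ with multiplicity at least $m_j$ at the $j$-th point.

**Lemma 2.** *Let $A\in H_2(Y)$ be the class of an embedded $J$-sphere of square $0$, or of the sum of two embedded $J$-spheres of square $-1$ meeting once transversally. Then each point of $Y$ lies on exactly one cycle in class $A$, and this cycle depends continuously on the point. All but finitely many of these cycles are embedded spheres.*

We call this compact connected family the *pencil* $A$.

*Proof.* After smoothing the node if necessary, $A$ is represented by an embedded symplectic sphere of square zero. So there is a connected cycle in class $A$ through each point. Since $A^2=0$ and $c_1(A)=2$, and since $c_1$ is characteristic, $A$ is primitive.

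The class $A$ pairs nonnegatively with every irreducible curve. So each component $C$ of a cycle in class $A$ has $C\cdot A=0$. It is therefore contained in, or disjoint from, any other cycle in that class. In particular, connected cycles in class $A$ have equal or disjoint supports.

By Zariski's lemma, the intersection form on the components of such a connected cycle is negative semidefinite, with kernel spanned by the cycle. Thus any cycle in class $A$ is a positive rational combination of disjoint connected ones. By primitivity it is a single one. This proves uniqueness, and continuity follows from Gromov compactness.

Irreducible members are embedded spheres by adjunction. A component of a reducible member has negative square, so it is determined by its class. Only finitely many such classes occur, by Gromov compactness. ∎

## 3. Limit polynomials

In Sections 3–5 we assume that Theorem A fails. Thus $\operatorname{int}P(a,1)\subset X=\mathbb{CP}^2(c)$, with $a\ge2$ and
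$$dc<a+k_{d-1}+2\qquad\text{for $d=2$ and all $d\ge4$}.\tag{2}$$
The cases $d=2$ and $d=4$ imply
$$c<a+1,\qquad 2c<a+4,\qquad 3c<a+8,\qquad 4c<a+11,\qquad 6c<2a+15.\tag{3}$$

Identify $\operatorname{int}P(a,1)$ symplectically with $\mathbb C^2$, with coordinates $(z,w)$ and Kähler form
$$\omega=d\lambda,\qquad \lambda=a\,z^*\lambda_0+w^*\lambda_0,\qquad \lambda_0=\frac{r^2}{1+r^2}\,\frac{d\theta}{2\pi}.$$
We call $\{w=0\}$ *the axis*. Fix $D\ge4$ with $k_D>Dc$, and put $p_j=(j,0)$ for $1\le j\le k_D$.

For each large $n$, choose $J_n$ on $X$ that is standard near $\{|z|,|w|\le n\}$ and generic elsewhere. Every closed curve leaves this bidisk. We may therefore assume that no $J_n$-line contains three of the $p_j$, and that no $J_n$-conic contains six of them. We pass to subsequences freely and often suppress $n$ in the notation for curves.

For a nonzero polynomial $f(z,w)$, considered up to scale, put
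$$x(f)=\deg_z f,\qquad y(f)=\deg_w f.$$
Its zero divisor has area $x(f)+a\,y(f)$. Let $\mathcal P_d$ be the compact space of polynomials, up to scale, with
$$x(f)+a\,y(f)\le dc.\tag{4}$$

A sequence of $J_n$-cycles *has limit $f$* if it converges on $\mathbb C^2$, as currents, to the divisor of $f$. Equivalently, on each bounded bidisk the cycles are eventually defined by holomorphic functions converging uniformly to $f$ [St]. So Hurwitz's theorem applies, and lower bounds on multiplicities at points pass to the limit.

**Lemma 3.**

(a) *Every sequence of $J_n$-cycles of degree $d$ has a subsequence with a limit in $\mathcal P_d$.*

(b) *Let $\mathcal Z_n$ be nonempty compact connected families of such cycles. After passing to a subsequence, the set $\mathcal L\subset\mathcal P_d$ of subsequential limits of their members is compact and connected, and each element of $\mathcal L$ is a limit along the whole sequence.*

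(c) *If the $\mathcal Z_n$ are pencils, then $\mathcal L$ has no isolated point, and each element of $\mathcal L$ is a limit of members that are embedded spheres in the blow-up.*

*Proof.* (a) The areas are at most $dc$. By Bishop's compactness theorem, a subsequence converges to an effective divisor in $\mathbb C^2$ of area at most $dc$. The form $\omega$ extends to a Kähler form on $\mathbb{CP}^1\times\mathbb{CP}^1$. By Bishop's extension theorem, a curve of finite area has analytic closure there, and this closure is algebraic by Chow's theorem. (See [Ch] for these three theorems.) The area bound is (4).

(b) Send a cycle to the restriction of its $\omega$-area measure to $\mathbb C^2$. This is a continuous map to the space of measures of mass at most $dc$, which is compact and metrizable in the vague topology. The same assignment embeds $\mathcal P_d$ in that space. Choose a subsequence along which the images of the $\mathcal Z_n$ converge in the Hausdorff metric. The limit is compact and connected, and it lies in $\mathcal P_d$ by (a).

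(c) Every point of $\mathbb C^2$ is a zero of some element of $\mathcal L$. So the connected set $\mathcal L$ is not a single point. Embedded spheres are dense in each pencil by Lemma 2. ∎

Call $f$ **flat** if $y(f)=0$. This is a closed condition. The next observation makes it open as well.

**Lemma 4.** *If $f\in\mathcal P_d$ is flat and $x(f)+a>dc$, then every element of $\mathcal P_d$ near $f$ is flat.*

*Proof.* Every nearby $g$ has $x(g)\ge x(f)$, so (4) forces $y(g)=0$. ∎

**Lemma 5.** *Every limit of lines through one of the $p_j$ is flat. Every limit of conics through four of the $p_j$ is flat.*

*Proof.* Given a convergent sequence of lines through $p_j$, apply Lemma 3(b) to the pencils of lines through $p_j$. A flat element of $\mathcal L$ has $x\ge1$. By Lemma 4 and (3), the flat elements form an open and closed subset of $\mathcal L$.

This subset is nonempty. Indeed, let $f$ be a limit of lines through $p_j$ and $(0,1)$. If $f$ were not flat, then either $x(f),y(f)\ge1$, or $x(f)=0$ and $y(f)\ge2$. Both possibilities contradict $c<a+1$. Hence all of $\mathcal L$ is flat.

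The pencil of conics through four of the points contains a pair of lines, whose limit is flat. Every flat limit of this pencil has $x\ge4$, and $2c<a+4$. So the same argument applies. ∎

Let $Y_n$ be the blow-up of $(X,J_n)$ at $p_1,\dots,p_6$, and put
$$B_i=3L-(E_1+\dots+E_6)-E_i,\qquad i=1,2.$$
Let $\ell_{ij}$ be the line through $p_i$ and $p_j$. Let $Q_j$ be the conic through the five points among $p_1,\dots,p_6$ other than $p_j$. For $j\ne i$, their proper transforms are $(-1)$-spheres meeting once, with sum in class $B_i$. So $B_i$ is a pencil. It consists of the cubics through the six points that are singular at $p_i$.

**Proposition 6.** *For some $i\in\{1,2\}$ and along some subsequence, there are members $Z_n$ of the pencil $B_i$ whose limit is flat and has a root $\zeta\notin\{1,\dots,6\}$.*

We first deduce Theorem A from this proposition.

## 4. Proof of Theorem A

For $4\le d\le D$, let $\ell_d$ be the $J_n$-line through $p_{k_{d-1}+1}$ and $p_{k_{d-1}+2}$. It contains no other $p_j$. By Lemma 5, we may assume that it has a flat limit $\varphi_d$.

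We now construct a path of configurations of $k_D$ points, divided into groups numbered $3,\dots,D$.

**Initial position of group 3.** Take $Z_n$, $i$ and $\zeta$ from Proposition 6. By Hurwitz's theorem, $Z_n$ contains a point $(\zeta_n,0)$ with $\zeta_n\to\zeta$. Group 3 consists of the nine points
$$p_1,\dots,p_6,\qquad (\zeta_n+\varepsilon,0),\qquad (i+\varepsilon,0),\qquad (i,\varepsilon).$$

Fix $n$ and let $\varepsilon\to0$. Any limit of degree three $J_n$-cycles through these points contains $p_1,\dots,p_6$ and $(\zeta_n,0)$, and has multiplicity at least two at $p_i$. By Lemma 2, it equals $Z_n$.

We can therefore choose $\varepsilon=\varepsilon_n>0$ so small that *every* sequence of degree three cycles through these nine points has the same flat limit as $Z_n$. We also arrange that the nine points avoid $\ell_4,\dots,\ell_D$.

**Initial position of group $d\ge4$.** This group has $k_d-k_{d-1}=d+1$ points. They are $p_{k_{d-1}+1}$, $p_{k_{d-1}+2}$, and $d-1$ further distinct points of $\ell_d$ lying on no $\ell_e$ with $e>d$.

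**The path.** There are successive stages $d=3,\dots,D$. During stage $d$, only points of group $d$ move, and they avoid $\ell_{d+1},\dots,\ell_D$.

* In stage 3, move the last three points to $p_7,p_8,p_9$. Keep the first eight points distinct and inside a bounded subset of the axis that is independent of $n$.
* In stage $d\ge4$, move the $d-1$ further points to $p_{k_{d-1}+3},\dots,p_{k_d}$.

The final configuration is $p_1,\dots,p_{k_D}$.

During stage $d$, every degree $D$ cycle through the configuration has the form
$$Z'+\ell_{d+1}+\dots+\ell_D,\tag{5}$$
where $Z'$ has degree $d$ and contains groups $3,\dots,d$. Indeed, if $d<D$, the cycle meets $\ell_D$ in $D+1$ distinct points and so contains it. The residual cycle contains all the earlier groups, and we repeat the argument.

Put $\mu_3=8$, and $\mu_d=k_{d-1}+2$ for $d\ge4$. The cycle $Z'$ contains $\mu_d$ distinct points of a fixed bounded subset of the axis. By (2) and (3),
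$$\mu_d+a>dc\qquad(3\le d\le D).\tag{6}$$

Apply Lemma 1 to this path for each $n$, and then apply Lemma 3(b). We obtain a compact connected set $\mathcal L\subset\mathcal P_D$. It is the union of the closed sets $\mathcal L^d$ of subsequential limits of cycles from stage $d$.

By (5), each element of $\mathcal L^d$ has the form $g\,\varphi_{d+1}\cdots\varphi_D$ with $g\in\mathcal P_d$. If $g$ is flat, Hurwitz's theorem on the axis gives $x(g)\ge\mu_d$. By (6) and Lemma 4, the nonflat elements of $\mathcal L^d$ form a closed set.

Hence the flat elements of $\mathcal L$ form an open and closed subset. This subset contains the limits of cycles through the initial configuration. So every element of $\mathcal L$ is flat.

In particular, a limit $f$ of cycles through the final configuration is flat and has the roots $1,\dots,k_D$. Then $x(f)\ge k_D>Dc$, contradicting (4). ∎

## 5. Proof of Proposition 6

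### 5.1. Cutting a sphere along a large bidisk

Let $u_n:S^2\to X$ be simple $J_n$-spheres of degree $d$ with limit $f$. Assume that no nonflat irreducible factor of $f$ is repeated. Put
$$K=\{|z|\le R,\ |w|\le R'\},\qquad R'\in[R_0,2R_0].$$
We take first $R$ large, then $R_0$ large, and then $n$ large. The value $R'$ is chosen in the proof of Lemma 7 and may depend on $n$.

The sphere avoids the corner of $K$ and is transverse to its two faces. The circles $u_n^{-1}(\partial K)$ cut $S^2$ into connected *inner pieces*, which map into $K$, and connected *outer pieces*. Orient each circle as the boundary of its inner piece. There are two kinds of circle.

* A *$z$-circle* lies in $\{|z|=R\}$. There is one for each branch of $\{f=0\}$ on which $z\to\infty$. Let $y(\gamma)\ge1$ and $x(\gamma)\ge0$ be the pole orders of $z$ and $w$ on this branch.
* A *$w$-circle* lies in $\{|w|=R'\}$, with $z$ near a root of the leading coefficient of $f$ as a polynomial in $w$. Put $y(\gamma)=0$, and let $x(\gamma)\ge1$ be the winding number of $w$.

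For an outer piece $O$, let $x(O)$ and $y(O)$ be the sums of these numbers over its boundary circles. Capping the circles with disks in $K$ gives a closed surface in $X$. Call its degree $e(O)$. Summing over the outer pieces, we have
$$\sum x(O)=x(f),\qquad \sum y(O)=y(f),\qquad \sum e(O)=d.$$
The first two identities count poles. The third holds because $K$ is contractible.

**Lemma 7.**

(a) *We have $e(O)\,c\ge x(O)+a\,y(O)$. In particular, $e(O)\ge1$.*

(b) *Let $F_n$ be $J_n$-curves of degree $e'$ with flat limit $\varphi$, defined on $K$ by functions $\varphi_n\to\varphi$. If $F_n$ is disjoint from $u_n(O)$, then*
$$e'\,e(O)=x(\varphi)\,y(O)+\sum_\gamma\operatorname{wind}_\gamma(\varphi_n),$$
*where the sum is over the $w$-circles in $\partial O$.*

*Proof.* (a) The piece $O$ has positive area, so Stokes' theorem gives
$$e(O)\,c>\sum_{\gamma\subset\partial O}\int_\gamma\lambda.$$
The numbers $x(O)$ and $y(O)$ take finitely many values, and $e(O)$ is an integer. It therefore suffices to make each integral arbitrarily close to $x(\gamma)+ay(\gamma)$.

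A $z$-circle converges smoothly to the corresponding circle on $\{f=0\}$. The integral over that circle tends to $x(\gamma)+ay(\gamma)$ as $R\to\infty$.

For a $w$-circle we have $\int_\gamma w^*\lambda_0=x(\gamma)R'^2/(1+R'^2)$. To bound the other term, consider the part of the curve in $\{|z|\le R,\ R_0\le|w|\le2R_0\}$. It is a branched cover of the $w$-annulus, of degree at most $x(f)$. As $n\to\infty$, the area of its $z$-projection, counted with multiplicity, tends to the corresponding area for $f$. That area tends to zero as $R_0\to\infty$. By the length–area inequality, we can choose a regular value $R'\in[R_0,2R_0]$ at which the $z$-projections of the $w$-circles have arbitrarily small total length. Then $\int_\gamma z^*\lambda_0$ is arbitrarily small.

(b) Intersect the capped surface with $F_n$. All intersections lie in the caps, and each cap contributes the winding number of $\varphi_n$ along its boundary. On a $z$-circle this number is $x(\varphi)y(\gamma)$. ∎

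Suppose now that Proposition 6 is false. Let $\mathcal L_1$ and $\mathcal L_2$ be the limit sets of the pencils $B_1$ and $B_2$, and put
$$\Pi(z)=\prod_{j=1}^6(z-j).$$

### 5.2. The flat limits

Every flat element of $\mathcal L_i$ is divisible by $(z-i)\Pi$. Suppose that one has degree at least $8$. Since $3c<a+8$, Lemmas 3(c) and 4 then give infinitely many flat elements of $\mathcal L_i$. Only finitely many flat elements of $\mathcal P_3$ have all their roots in $\{1,\dots,6\}$, so Proposition 6 would hold.

The members $\ell_{ij}+Q_j$ have flat limits, by Lemma 5. Thus $\mathcal L_i$ has exactly one flat element, namely $(z-i)\Pi$. Applying this to $\ell_{12}+Q_2$ and $\ell_{16}+Q_6$, we find that
$$\ell:=\ell_{12}\ \text{ has limit }(z-1)(z-2),\qquad Q:=Q_6\ \text{ has limit }\ \Pi/(z-6).\tag{7}$$

### 5.3. Nearby cubics

By Lemma 3(c), there are infinitely many nonflat $f\in\mathcal L_i$ near $(z-i)\Pi$. Fix one. It has $x(f)\ge7$ and $y(f)\ge1$. From (3) and (4) we get
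$$x(f)=7,\qquad y(f)=1,\qquad 3c\ge a+7.$$
Together with $4c<a+11$, this gives $c<4$. The multiplicity conditions at $p_1,\dots,p_6$ show that, up to scale,
$$f=(z-i)\bigl(q(z)w-\Pi(z)\bigr)$$
for a nonzero polynomial $q$.

**Claim.** *The polynomial $q$ is constant.*

*Proof.* Write $f$ as a limit of members of $B_i$ that are embedded spheres in $Y_n$, and cut them as in §5.1. In $Y_n$ they are disjoint from the proper transform of $\ell$, because $B_i\cdot(L-E_1-E_2)=0$.

There is exactly one $z$-circle. Let $O$ be the outer piece that it bounds. Then $y(O)=1$ and $1\le e(O)\le3$.

If $e(O)=1$, then Lemma 7(a) and $c<a+1$ give $x(O)=0$. So $O$ has no $w$-circles. Lemma 7(b), applied to $\ell$, now gives $e(O)=2$, a contradiction.

If $e(O)=2$, there is exactly one other outer piece. It has degree one, so it has $x\le c<4$. Hence $x(O)\ge4$, and Lemma 7(a) gives $2c\ge a+4$. This contradicts (3).

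Thus $e(O)=3$, and $O$ is the only outer piece. Every inner piece is therefore a disk. On the disk bounded by the $z$-circle, $z$ has degree one. So this disk is a holomorphic graph
$$w=\psi_n(z),\qquad |z|\le R.$$
Its boundary values converge to $\Pi/q$. By the maximum principle, $\psi_n\to\Pi/q$ uniformly on the disk, and $\Pi/q$ has no pole there.

The remaining inner pieces converge to the divisor of $(z-i)q$. They therefore meet the graph with total multiplicity $1+\deg q$. But the only singular point of the cubic is $p_i$. This point has multiplicity two and is resolved by one blow-up, so two branches there meet with multiplicity one. Hence $\deg q=0$. ∎

We may now choose distinct nonzero constants $v_1,v_2$ and members $F_{i,n}$ of $B_i$, embedded in $Y_n$, with limits
$$(z-i)(w-v_i\Pi),\qquad i=1,2.$$
The proof of the claim shows that, over any fixed large disk and for $n$ large, $F_{i,n}$ contains a graph $w=\psi_{i,n}(z)$. This graph passes through $p_1,\dots,p_6$, and $\psi_{i,n}\to v_i\Pi$.

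### 5.4. A pencil of sextics

Blow up $Y_n$ at the two points $s_{i,n}=(0,\psi_{i,n}(0))$. For large $n$, each of them lies on only one of the two cubics, and neither lies on $\ell$ or $Q$. Since $B_1\cdot B_2=1$, the proper transforms of the cubics are $(-1)$-spheres meeting once. Lemma 2 gives a pencil in the class
$$A=6L-3E_1-3E_2-2(E_3+E_4+E_5+E_6)-E_7-E_8.$$
The class $A$ has zero intersection with the proper transforms of $F_{1,n}$, $F_{2,n}$, $\ell$ and $Q$. Its irreducible members are therefore disjoint from all four in the blow-up.

The limit set of this pencil contains
$$g_0=(z-1)(z-2)(w-v_1\Pi)(w-v_2\Pi),$$
which has $x=14$ and $y=2$. By Lemma 3(c), there are embedded spheres $S_n$ in the pencil whose limit $g\ne g_0$ is as close to $g_0$ as we wish. Since $6c<2a+15$, we have
$$x(g)=14,\qquad y(g)=2.$$

**The form of $g$.** The multiplicity conditions give
$$g=(z-1)(z-2)\bigl(h_2(z)w^2+h_1(z)\Pi w+h_0\Pi^2\bigr),$$
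where $h_0$ is a nonzero constant. Normalize $h_0=v_1v_2$, and put
$$h(z,v)=h_2(z)v^2+h_1(z)v+h_0.$$

The graph of $\psi_{i,n}$ meets $S_n$ only at $p_1,\dots,p_6$ and $s_{i,n}$, with total multiplicity $3+3+4\cdot2+1=15$. By Hurwitz's theorem, the polynomial
$$g(z,v_i\Pi)=(z-1)(z-2)\,\Pi^2\,h(z,v_i)$$
is zero or has degree at most $15$. It vanishes at $z=0$. Hence $h(z,v_i)$ is a constant multiple of $z$.

A quadratic in $v$ is determined by its values at $0,v_1,v_2$. So
$$h(z,v)=(v-v_1)(v-v_2)+z\,v\,(\eta_0+\eta_1v),$$
where the constants $\eta_0,\eta_1$ are small and not both zero.

In particular, $g$ has no repeated factor. Its zero set has an irreducible component $\Gamma$, birationally parametrized by
$$z=-\frac{(v-v_1)(v-v_2)}{v(\eta_0+\eta_1v)},\qquad w=v\,\Pi(z).\tag{8}$$
Both $v=0$ and $v=\infty$ are ends of $\Gamma$. At $v=0$, the function $z$ has a pole. At $v=\infty$, it has a pole if $\eta_1=0$. If $\eta_1\ne0$, it tends to the large number $-1/\eta_1$, and $w$ has a pole.

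**The outer pieces.** Cut $S_n$ as in §5.1. The leading coefficient of $g$ in $w$ is $(z-1)(z-2)(1+\eta_1z)$. So there are $w$-circles $\gamma_1$ and $\gamma_2$ near $z=1$ and $z=2$, each with $x=1$. If $\eta_1\ne0$, there is one further $w$-circle, belonging to the end $v=\infty$.

For $j=1,2$, the line $z=j$ meets the other components of $\{g=0\}$ only at $p_j$, which is an ordinary triple point. The curve $S_n$ also has multiplicity three there. After blowing up $p_j$, the proper transforms of $S_n$ therefore converge to that of $\{g=0\}$. In this limit, the line is a smooth component disjoint from the others.

It follows that $\gamma_j$ bounds an inner disk that passes smoothly through $p_j$ and through no other blown-up point. This disk meets each of $\ell$ and $Q$ exactly once, transversally at $p_j$. So the defining functions of both curves wind once along $\gamma_j$. By (7), they have winding number zero along the possible third $w$-circle.

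For an outer piece $O$, let $r(O)$ be the number of circles $\gamma_1,\gamma_2$ in its boundary. Lemma 7(b), applied to $\ell$ and to $Q$, gives
$$e(O)=2y(O)+r(O),\qquad 2e(O)=5y(O)+r(O).$$
Thus
$$r(O)=y(O),\qquad e(O)=3y(O).\tag{9}$$
Since $e(O)\ge1$, every outer piece has $y(O)\ge1$.

The circles belonging to the ends $v=0$ and $v=\infty$ bound the same inner piece. To see this, join the two ends by a path in $\Gamma\cap K$ that avoids the singular points of $\{g=0\}$. Near this path, $S_n$ converges smoothly.

Since $S_n$ is a sphere, these two circles bound *different* outer pieces $O_0$ and $O_\infty$. As $y(g)=2$, there are no other outer pieces. By (9), each of the two has $y=r=1$ and $e=3$.

The boundary of $O_0$ therefore consists of the circle at $v=0$ and one of $\gamma_1,\gamma_2$. The pole of $z$ at $v=0$ is simple, so by (8) the pole of $w$ there has order five. Hence
$$x(O_0)=6,\qquad x(O_\infty)=14-6=8.$$
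Lemma 7(a), applied to $O_\infty$, gives $3c\ge a+8$. This contradicts (3), and proves Proposition 6. ∎

## 6. Proof of Theorem B

Put $b=c-d>0$ and $\delta=(d-1)(d-2)/2$. The hypothesis is equivalent to
$$a<db+\delta.\tag{10}$$

Choose an algebraic rational curve $\Sigma\subset\mathbb{CP}^2(b)$ of degree $d$ with $\delta$ ordinary nodes, and a line $\ell$ meeting it transversally in $d$ smooth points. Let $\nu:S^2\to\Sigma$ be the normalization. Mark the preimages of the nodes and of $\Sigma\cap\ell$.

**A neighborhood of $\Sigma$.** At each double point of $\Sigma\cup\ell$, choose holomorphic coordinates $\xi$ in which the two branches are the axes. We change the Kähler form within its class so that it is a constant multiple of the standard form near $\xi=0$.

To do this, take a local potential $\phi$ with $\phi(0)=0$ and $\phi\ge2\eta|\xi|^2$ for some $\eta>0$. Replace it by a regularized maximum of $\phi$ and $\eta|\xi|^2+\eta'$, with $\eta'>0$ small. Call the resulting form $\omega_0$, and rescale the coordinates to be Darboux coordinates.

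The normal bundle $N\to S^2$ of $\nu$ has degree $3d-2>0$. The charts trivialize it near the marked points. Choose a unitary connection that is trivial there and has nonnegative curvature $\kappa$, supported in a small closed disk away from the marked points.

Let $\rho$ be $\pi$ times the squared norm on $N$. Let $\alpha$ be the connection form, normalized to have integral one on each fiber circle, so that $d\alpha=-\kappa$. We omit pullbacks from $S^2$ to $N$ from the notation. Put $\sigma=\nu^*\omega_0$.

For small $\varepsilon$, the symplectic neighborhood theorem gives a symplectic immersion
$$\iota:\bigl(N_\varepsilon=\{\rho<\varepsilon\},\ \sigma+d(\rho\alpha)\bigr)\longrightarrow(\mathbb{CP}^2,\omega_0)$$
that extends $\nu$ and agrees with the charts near the marked points. Shrinking $\varepsilon$, we arrange the following.

* We have $\sigma-\varepsilon\kappa>0$.
* The set $\iota^{-1}(\ell)$ consists of $d$ fibers.
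* The map $\iota$ is injective except near the nodes. At a node it identifies the parts of $N_\varepsilon$ over two disks $D',D''\subset S^2$ of $\sigma$-area $\varepsilon$, interchanging base and fiber.

**Inflation.** Choose a smooth nondecreasing function $\chi:[0,\varepsilon]\to[-1,0]$ that equals $-1$ near $0$ and $0$ near $\varepsilon$. Then
$$\tau=d\bigl(\chi(\rho)\alpha\bigr)=\chi'(\rho)\,d\rho\wedge\alpha-\chi(\rho)\kappa$$
extends to a smooth closed form on $N_\varepsilon$, with compact support and fiber integral one. Its pushforward $\iota_*\tau$, defined by summing over preimages, is Poincaré dual to $[\Sigma]$.

For $0\le t\le1$, put $\omega_t=\omega_0+t\,\iota_*\tau$. Then
$$\iota^*\omega_t=\sigma+t\sigma'-(\rho+t\chi)\kappa+(1+t\chi')\,d\rho\wedge\alpha.\tag{11}$$
Here $\sigma'\ge0$ is the contribution of the other branch at the nodes. It is a form on $S^2$, supported in the $2\delta$ disks $D',D''$, with integral one on each.

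By (11), every $\omega_t$ is symplectic and is positive on $\ell$. The area of $\ell$ is $b+td$. The forms $\frac{c}{b+td}\omega_t$ are therefore cohomologous, and the first of them is joined to the Fubini–Study form through Kähler forms. Moser's argument for the pair $(\mathbb{CP}^2,\ell)$ gives
$$(\mathbb{CP}^2\setminus\ell,\ \omega_1)\cong\operatorname{int}B(c).\tag{12}$$

**The polydisk.** Remove from $S^2$:

* the disk supporting $\kappa$;
* the $d$ points over $\ell$;
* the closure of *one* of the two disks $D',D''$ at each node;
* disjoint arcs joining these sets in a tree.

What remains is an open disk $U$. If $\varepsilon$ and the disk supporting $\kappa$ are small, the $(\sigma+\sigma')$-area of $U$ is as close as we wish to $db+2\delta-\delta=db+\delta$. By (10), we may assume that it exceeds $a$.

The map $\iota$ is injective on $N_\varepsilon|_U$, and its image misses $\ell$. The connection is flat over $U$, hence trivial. By (11), $(N_\varepsilon|_U,\iota^*\omega_1)$ is the product of $(U,\sigma+\sigma')$ with an open disk of area $1+\varepsilon$. This product contains $P(a,1)$, and (12) completes the proof. ∎
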